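\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eeta}{\boldsymbol{\eta}}
\newcommand{\nnu}{\boldsymbol{\nu}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\STEP}[1]{\smallskip\noindent\underline{\emph{Step #1}}}
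\newcommand{\HEAD}[1]{\medskip\noindent\textbf{\emph{#1.}}}

\begin{document}

\title{The superposition principle for vortex sheets of distinguished sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The superposition principle represents a positive solution of the continuity equation by a measure on curves, provided that the flux is a finite measure. This fails in general for the planar Euler equations with measure vorticity, where the flux is only a distribution of order one.

We prove a superposition principle for nonnegative vorticity. Its basis is an a priori estimate: in a smooth Euler flow with nonnegative vorticity of total circulation $M$, \emph{every} particle satisfies $|X(t)-X(s)|^2\le 3M|t-s|$. The proof combines a topological bound on winding numbers with Melnikov's identity for the Cauchy kernel.

By localizing this estimate, we show that every weak limit of such flows is a superposition of $\frac12$-H\"older curves of class $H^{1/2}_{\rm loc}$. The curves solve the characteristic equation at every time at which the Biot--Savart integral converges absolutely. If the limit has no atoms, their line integrals also reproduce the distributional flux. This gives a Lagrangian description of the vortex sheets constructed by Delort, for all his nonnegative data and for all times. For positive point vortices we obtain a H\"older bound independent of their number.
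\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The superposition principle turns the Eulerian description of a flow of mass into a Lagrangian one. Let $(\mu_t)_t$ be a narrowly continuous curve of positive measures solving
\begin{equation}\label{e:CE}
\partial_t\mu+\dive\nnu=0 .
\end{equation}
If $\nnu=v\mu$ with $v\in L^1(\mu)$, then the $\mu_t$ are the time marginals of a measure $\eeta$ carried by integral curves of $v$; see \cite{Amb04} and \cite[Sec.~8.2]{AGS08}. Almi, Rossi and Savar\'e \cite{ARS25} have allowed $\nnu$ to be a vector measure with a part singular to $\mu$. Under a minimality condition on that part, they represent \emph{both} $\mu$ and $\nnu$ by curves of bounded variation. Metric versions are given in \cite{ALS24,ALS26}. In these results, as in Smirnov's theorem \cite{Smi93}, the mean length of the curves is controlled by the mass of the flux, or by the variation of $t\mapsto\mu_t$ in the distance $W_1$.

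This paper concerns a classical equation of the form \eqref{e:CE} for which no such control is available.

\HEAD{The vorticity equation and its flux}
The vorticity $\omega$ of a planar ideal fluid solves
\begin{equation}\label{e:Euler}
\partial_t\omega+\dive(u\,\omega)=0,\qquad u=K*\omega,\qquad K(z):=\frac{z^\perp}{2\pi|z|^2},\quad z^\perp:=(-z_2,z_1).
\end{equation}
For a vortex sheet, $\omega_t$ is a measure and $u$ need not be defined on its support. The product $u\,\omega$ is then understood as the distribution
\begin{equation}\label{e:flux}
\langle\nnu(\omega),\xi\rangle:=\frac12\iint_{y\ne z}\big(\xi(y)-\xi(z)\big)\cdot K(y-z)\dd\omega(y)\dd\omega(z),\qquad \xi\in\Lip(\R^2;\R^2).
\end{equation}
Delort \cite{Del91} constructed global weak solutions for compactly supported data $0\le\omega_0\in H^{-1}$, as limits of smooth solutions; see also \cite{Maj93,Sch95}. Existence without the sign condition has recently been obtained in \cite{Li26,DW26}. In Delort's class $\nnu(\omega)$ can fail to be a measure (Example~\ref{ex:log}). It is thus natural to ask whether the vorticity still moves along curves.

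Lagrangian descriptions are known for bounded vorticity \cite{Yud63}, for solutions with integrable vorticity obtained by approximation \cite{BBC16,CNSS17}, and for finitely many point vortices in a bounded background \cite{LM09}. For sheets that are assumed to remain regular curves, the relation with the Birkhoff--Rott equation is studied in \cite{LNS07}. We know of no Lagrangian description for general measure data.

The missing ingredient is a modulus of continuity for the trajectories of the smooth approximations. The confinement estimates of \cite{Mar94,ISG99,CFW26} bound the size of the support, but do not control the motion inside it. The closest earlier result is due to Donati and Godard-Cadillac \cite{DGC23}. They prove that the trajectories of $N$ point vortices without neutral clusters are $\frac12$-H\"older, with a constant that depends on $N$ and on the individual circulations.

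\HEAD{Overview of the results}
Throughout, $\omega\ge0$ and $M:=\omega_t(\R^2)$.
\begin{enumerate}
\item In \textbf{Theorem~\ref{t:holder}} we show that the flow $X_{s,t}$ of any smooth compactly supported solution satisfies
\begin{equation}\label{e:intro-holder}
|X_{s,t}(x)-x|^2\le 3M|t-s|\qquad\text{for all }x\in\R^2,\ s,t\in\R .
\end{equation}
No norm of $\omega$ other than its mass enters. The exponent is optimal, and the sign condition cannot be dropped.
\item In \textbf{Theorem~\ref{t:local}} we localize \eqref{e:intro-holder}. The displacement $D=|X_{s,t}(x)-x|$ obeys
\begin{equation}\label{e:intro-local}
D\le\Lambda\,|t-s|\int\frac{\mathrm d\omega_s(y)}{D+|x-y|}
\end{equation}
with an absolute constant $\Lambda$. Note that only the vorticity at the starting time appears. We also obtain a first order expansion of the trajectory.
\item In \textbf{Theorem~\ref{t:super}} we prove the superposition principle. Every weak limit $(\omega_t)_t$ of smooth solutions is the family of marginals of a measure $\eeta$ on curves satisfying \eqref{e:intro-holder} and \eqref{e:intro-local}. Each curve solves $\gamma'(t)=(K*\omega_t)(\gamma(t))$ at every $t$ at which the integral on the right converges absolutely. If the $\omega_t$ have no atoms, then for all compact intervals $I$ and bounded Lipschitz fields $\xi$
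\begin{equation}\label{e:intro-flux}
\int_I\langle\nnu(\omega_t),\xi(t,\cdot)\rangle\dd t=\int\Big(\int_I\xi(t,\gamma(t))\cdot\mathrm d\gamma(t)\Big)\dd\eeta(\gamma).
\end{equation}
\end{enumerate}
The last result applies to Delort's solutions (Corollary~\ref{c:delort}) and to mean-field limits of positive point vortices (Corollary~\ref{c:points}). It concerns limits of exact Euler flows. We do not prove it for arbitrary weak solutions or for vanishing viscosity limits, and we do not claim that $\eeta$ is unique.

\HEAD{Winding numbers}
The proof of \eqref{e:intro-holder} compares two bounds on the number of turns that the vorticity makes around a trajectory $c$. The first is algebraic: the $\omega$-integral of the angular velocity about $c$ is at least $\pi|c'|^2$. This follows from Melnikov's identity \cite{Mel95}, a basic tool in the theory of the Cauchy integral \cite{MV95}. The second is topological. Among the particles that start on a half-line, choose the one that ends farthest in the direction opposite to the half-line. Then the angle swept around it by any other particle is at most $3\pi$. Hence this particular trajectory has action at most $3M$, and it advances at least as far as the endpoint of the half-line. Averaged winding numbers are classical in area-preserving dynamics \cite{GG97}, and twisting has been used to study the long-time behaviour of Euler flows in \cite{DEJ24}.

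\HEAD{Line integrals at the critical exponent}
Identity \eqref{e:intro-flux} does not follow from \eqref{e:intro-holder}. The marginals determine the flux only up to a divergence-free term, and $\frac12$ is exactly the exponent at which Young's integral \cite{You36} breaks down: small loops can vanish in the limit and still contribute to line integrals. We rule this out by an $H^{1/2}$ estimate, based on a localized moment of inertia in the spirit of \cite{MP93}. That estimate needs \eqref{e:intro-local}, and the proof of \eqref{e:intro-local} needs that estimate. We obtain both by showing that a large constant in \eqref{e:intro-local} can always be halved.

\begin{example}\label{ex:circle}
Let $\omega$ be the uniform measure of mass $M$ on the unit circle. Its radial mollifications are stationary solutions. In each of them, a particle at radius $r$ whose orbit encloses circulation $m$ has angular velocity $m/(2\pi r^2)$. Hence $\eeta$ is the image of $\frac1{2\pi}\,\mathrm d\theta\dd m$ under
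\[
[0,2\pi]\times[0,M]\ni(\theta,m)\longmapsto\big(t\mapsto e^{i(\theta+mt/2\pi)}\big).
\]
The speeds fill the interval between the two one-sided traces $0$ and $M/2\pi$ of $|u|$. Their mean is the Birkhoff--Rott speed $M/4\pi$, in agreement with \eqref{e:intro-flux}. Thus, even for a smooth steady sheet, the limit of the flows is a measure on curves and not a map.
\end{example}

\medskip\noindent\textbf{Plan of the paper.}
Section~\ref{s:prelim} collects notation and elementary lemmas. Section~\ref{s:holder} proves \eqref{e:intro-holder}, and Section~\ref{s:local} its local version. Section~\ref{s:super} contains the superposition principle and its applications. The examples in Section~\ref{s:examples} discuss sharpness.

\section{Notation and preliminary results}\label{s:prelim}

We use the following notation.
\begin{center}\small
\begin{tabular}{ll}
$B(x,r)$, $\overline B(x,r)$ & open and closed discs in $\R^2$\\
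$\Mp$ & finite, nonnegative, nonzero Borel measures on $\R^2$\\
$\Gamma$ & $\mathrm C(\R;\R^2)$, with the Polish topology of locally uniform convergence\\
$\sfe_t$ & the evaluation map $\Gamma\ni\gamma\mapsto\gamma(t)$\\
$\chi$ & a fixed smooth radial function, $0\le\chi\le1$, equal to $1$ on $\overline B(0,1)$ and to $0$ off $B(0,2)$\\
$\chi_R$, $K_R$ & $\chi_R(z):=\chi(z/R)$ and $K_R:=(1-\chi_R)K$\\
$a\lesssim b$ & $a\le Cb$ with an \emph{absolute} constant $C$
\end{tabular}
\end{center}
Narrow convergence of measures means convergence against bounded continuous functions.

\subsection{Regular solutions and their limits}

\begin{definition}
A \emph{regular solution} is a smooth solution of \eqref{e:Euler} on $\R\times\R^2$ with $0\le\omega_0\in \mathrm C^\infty_{\rm c}(\R^2)$ and $\omega_0\not\equiv0$. A family $(\omega_t)_{t\in\R}\subset\Mp$ is a \emph{limit solution} if there are regular solutions $\omega^n$ such that $\omega^n_t\to\omega_t$ narrowly for every $t$.
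\end{definition}

We recall the classical facts on regular solutions \cite{MB02}. They exist globally for each such datum. On bounded time intervals, the supports of $\omega_t$ stay in a bounded set, and $(1+|x|)|u|$ and $|\nabla u|$ are bounded. The flow maps $X_{s,t}$, defined by $\partial_tX_{s,t}=u(t,X_{s,t})$ and $X_{s,s}=\mathrm{id}$, are diffeomorphisms of $\R^2$, and $\omega_t=(X_{s,t})_\sharp\omega_s$. Since $K$ is odd, $\langle\nnu(\omega_t),\xi\rangle=\int\xi\cdot u\dd\omega_t$.

\subsection{Two kernel estimates}

\begin{lemma}\label{l:melnikov}
Let $\mu\ge0$ have a bounded, compactly supported density, and let $v=K*\mu$. For every $c\in\R^2$,
\begin{equation}\label{e:melnikov}
\int K(y-c)\cdot\big(v(y)-v(c)\big)\dd\mu(y)\ge\frac12|v(c)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $c,y,z$ be distinct, and set $a=y-c$, $b=z-c$. Melnikov's identity \cite{Mel95} reads
\[
\frac{a\cdot b}{|a|^2|b|^2}+\frac{a\cdot(a-b)}{|a|^2|a-b|^2}+\frac{b\cdot(b-a)}{|b|^2|a-b|^2}
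=\frac{2\big(|a|^2|b|^2-(a\cdot b)^2\big)}{|a|^2|b|^2|a-b|^2},
\]
as one checks by clearing denominators. Therefore
\[
K(c-y)\cdot K(c-z)+K(y-c)\cdot K(y-z)+K(z-c)\cdot K(z-y)\ge0 .
\]
Each term is $\mu\otimes\mu$-integrable, and integration gives $|v(c)|^2+2\int K(y-c)\cdot v(y)\dd\mu(y)\ge0$. Since $\int K(y-c)\dd\mu(y)=-v(c)$, this is \eqref{e:melnikov}.
\end{proof}

\begin{lemma}\label{l:kernel}
Let $r>0$, and let $\xi\in \mathrm C^1(\R^2;\R^2)$ satisfy $|\xi(y)|\le(r+|y|)^{-1}$ and $|\mathrm D\xi(y)|\le(r+|y|)^{-2}$. Then
\[
|\xi(y)-\xi(z)|\le\frac{4|y-z|}{(r+|y|)(r+|z|)}\qquad\text{for all }y,z\in\R^2 .
\]
\end{lemma}

\begin{proof}
Assume $|y|\le|z|$. If $|y-z|\le(r+|z|)/2$, then $r+|\cdot|\ge(r+|z|)/2$ on the segment $[y,z]$, and we use the bound on $\mathrm D\xi$. Otherwise we use $|\xi(y)-\xi(z)|\le2(r+|y|)^{-1}$.
\end{proof}

Up to an absolute factor, $K_R$ satisfies these assumptions with $r=R$.

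\subsection{Potentials and the intrinsic radius}
For $\mu\in\Mp$, $x\in\R^2$ and $r>0$ set
\[
P_\mu(x,r):=\int\frac{\mathrm d\mu(y)}{r+|x-y|},\qquad
G_\mu(x,r):=\int\frac{r^{1/2}\dd\mu(y)}{(r+|x-y|)^{3/2}}\le P_\mu(x,r).
\]
We also allow $r=0$ in $P_\mu$. Thus $P_\mu(x,0)<\infty$ means that the Biot--Savart integral at $x$ converges absolutely, with no atom at $x$. The function $r\mapsto P_\mu(x,r)$ is decreasing, whereas $r\mapsto rP_\mu(x,r)$ is nondecreasing and at most $\mu(\R^2)$. For $\tau>0$, let $\rho_\mu(x,\tau)$ be the unique $r>0$ such that
\[
r=\tau P_\mu(x,r).
\]

\begin{lemma}\label{l:rho}
The function $\rho=\rho_\mu$ is increasing in $\tau$ and has the following properties.
\begin{enumerate}
\item For $r\ge0$, one has $r\le\rho(x,\tau)$ if and only if $r\le\tau P_\mu(x,r)$. Moreover $\rho(x,\tau)^2\le\tau\mu(\R^2)$ and $\rho(x,\tau)\le\tau P_\mu(x,0)$.
\item $\frac12\rho(x,\tau)\le\rho(x,\tau/2)\le\frac1{\sqrt2}\rho(x,\tau)$.
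\item If $r=\rho(x,\tau)$ and $d=|x-y|$, then $\rho(y,\tau)\le\sqrt{r(r+d)}\le r+d/2$.
\item If $\mu_n\to\mu$ narrowly and $x_n\to x$, then $\rho_{\mu_n}(x_n,\tau)\to\rho_\mu(x,\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity in $\tau$, (1) and (2) follow from the monotonicity of $P_\mu$ and of $rP_\mu$. For (3), the triangle inequality gives $\tau P_\mu(y,r+d)\le\tau P_\mu(x,r)=r$. Hence $r':=\rho(y,\tau)\le r+d$, and
\[
(r')^2=\tau r'P_\mu(y,r')\le\tau(r+d)P_\mu(y,r+d)\le r(r+d).
\]
For (4), note that $P_{\mu_n}(x_n,r)\to P_\mu(x,r)$ for each $r>0$, and that $r-\tau P_\mu(x,r)$ is strictly increasing in $r$.
\end{proof}

When $\mu=\omega_s$ we write $P_s$, $G_s$ and $\rho_s$.

\subsection{Line integrals along rough curves}
Let $I=[s,t]$, and let $\cD_k(I)$ be its partition into $2^k$ intervals of equal length. For a continuous curve $\gamma$ set
\[
Q^k_I(\gamma):=\sum_{j\ge k}\ \sum_{[a,b]\in\cD_j(I)}|\gamma(b)-\gamma(a)|^2,\qquad Q_I:=Q_I^0 .
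\]
These functionals are lower semicontinuous on $\Gamma$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:QH1}
Q_I(\gamma)\le2|I|\int_I|\gamma'|^2\qquad\text{if }\gamma\in \mathrm C^1 .
\end{equation}
For a bounded Lipschitz field $\xi\colon I\times\R^2\to\R^2$ consider the Riemann sums
\[
S_k(\gamma):=\sum_{[a,b]\in\cD_k(I)}\xi(a,\gamma(a))\cdot\big(\gamma(b)-\gamma(a)\big).
\]
If $m$ denotes the midpoint of $[a,b]$, then
\[
S_{j+1}(\gamma)-S_j(\gamma)=\sum_{[a,b]\in\cD_j(I)}\big(\xi(m,\gamma(m))-\xi(a,\gamma(a))\big)\cdot\big(\gamma(b)-\gamma(m)\big).
\]
Hence, whenever $Q_I(\gamma)<\infty$, the limit $\int_I\xi\cdot\mathrm d\gamma:=\lim_kS_k(\gamma)$ exists, and
\begin{equation}\label{e:young}
\Big|\int_I\xi\cdot\mathrm d\gamma-S_k(\gamma)\Big|\lesssim\Lip(\xi)\big(Q_I^k(\gamma)+2^{-k}|I|^2\big).
\end{equation}
The term $2^{-k}|I|^2$ can be omitted if $\xi$ does not depend on time. For $\mathrm C^1$ curves we recover the usual line integral.

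\section{Winding numbers and the H\"older estimate}\label{s:holder}

The main result of this section is the following a priori bound.

\begin{theorem}\label{t:holder}
The flow of a regular solution with circulation $M$ satisfies
\begin{equation}\label{e:holder}
|X_{s,t}(x)-x|^2\le3M|t-s|\qquad\text{for all }x\in\R^2\text{ and }s,t\in\R .
\end{equation}
\end{theorem}

Fix $s<t$ and a trajectory $c$. For $y\ne c(s)$, the curve $Z_y(\sigma):=X_{s,\sigma}(y)-c(\sigma)$ never vanishes. The total change of its argument over $[s,t]$ is
\begin{equation}\label{e:W}
W(y):=2\pi\int_s^tK(Z_y(\sigma))\cdot Z_y'(\sigma)\dd\sigma .
\end{equation}
The integrand is bounded uniformly in $y$, because $u$ is Lipschitz. For a general trajectory $c$, the function $W$ may be very large. The next lemma selects trajectories for which it is not.

\begin{lemma}[Extremal trajectories]\label{l:extremal}
Let $s<t$, $x\in\R^2$ and $|e|=1$. There is $r_0\ge0$ such that the trajectory $c(\sigma):=X_{s,\sigma}(x-r_0e)$ satisfies
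\begin{equation}\label{e:extremal}
\big(c(t)-c(s)\big)\cdot e\ge\big(X_{s,t}(x)-x\big)\cdot e+r_0,\qquad |W(y)|\le3\pi\quad\text{for all }y\ne c(s).
\end{equation}
\end{lemma}

\begin{proof}
Write $X=X_{s,t}$. As $u$ is bounded, $|X_{s,\sigma}(y)-y|$ is bounded uniformly for $y\in\R^2$ and $\sigma\in[s,t]$. In particular, $r\mapsto X(x-re)\cdot e$ attains its maximum over $[0,\infty)$ at some $r_0$. This gives the first inequality in \eqref{e:extremal}.

Set $\Omega:=\R^2\setminus\{c(s)\}$ and
\[
L:=\{c(s)-re:r>0\},\qquad S:=X^{-1}\big(\{c(t)+re:r>0\}\big).
\]
Both sets are connected and relatively closed in $\Omega$. They are disjoint, since $X(y)\cdot e\le c(t)\cdot e$ for $y\in L$. Measuring angles from $e$, let
\[
\alpha\colon\Omega\setminus L\to(-\pi,\pi),\qquad\beta\colon\Omega\setminus S\to(0,2\pi)
\]
be the arguments of $y-c(s)$ and of $X(y)-c(t)$, respectively. They are continuous. The function $W$ is continuous on $\Omega$, and it tends to $0$ at infinity because the displacements are bounded.

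On $L$ we have $W\equiv\beta-\pi$ modulo $2\pi$. Both sides are continuous on $L$ and tend to $0$ at infinity along $L$, so they coincide. Likewise $W\equiv-\alpha$ modulo $2\pi$ on $S$, and $\alpha\to0$ at infinity along $S$. Hence
\begin{equation}\label{e:WLS}
W=\beta-\pi\ \text{ on }L,\qquad W=-\alpha\ \text{ on }S,
\end{equation}
and $|W|<\pi$ on $L\cup S$.

Now let $y\in\Omega\setminus(L\cup S)$. Starting from $y$, follow the circle centred at $c(s)$ until it first meets $L\cup S$, at a point $z$. Before $z$, the function $W-\beta+\alpha$ is continuous with values in $2\pi\Z$, so it is constant. If $z\in L$, then $\alpha\to\pm\pi$ and $W-\beta\to-\pi$ as we approach $z$, by \eqref{e:WLS}. If $z\in S$, then $\beta$ tends to $0$ or $2\pi$, and $W+\alpha\to0$. In both cases the constant is $0$ or $-2\pi$. Since $\beta(y)-\alpha(y)\in(-\pi,3\pi)$, we conclude that $|W(y)|<3\pi$.
\end{proof}

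\begin{proof}[Proof of Theorem~\ref{t:holder}]
Since $X_{t,s}=X_{s,t}^{-1}$, we may assume $s<t$. Let $|e|=1$, and let $c$ be given by Lemma~\ref{l:extremal}. We integrate \eqref{e:W} against $\omega_s$, use $\omega_\sigma=(X_{s,\sigma})_\sharp\omega_s$, and apply Lemma~\ref{l:melnikov}:
\[
\frac{3M}2\ge\frac1{2\pi}\int W\dd\omega_s
=\int_s^t\!\!\int K\big(y-c(\sigma)\big)\cdot\big(u(\sigma,y)-u(\sigma,c(\sigma))\big)\dd\omega_\sigma(y)\dd\sigma
\ge\frac12\int_s^t|c'|^2 .
\]
Thus $(X_{s,t}(x)-x)\cdot e\le|c(t)-c(s)|\le\sqrt{3M(t-s)}$. As $e$ is arbitrary, \eqref{e:holder} follows.
\end{proof}

\section{The local displacement estimate}\label{s:local}

Theorem~\ref{t:holder} gives compactness of trajectories. To identify the motion of the limit curves we need an estimate that depends on the distribution of vorticity near the particle.

\begin{theorem}\label{t:local}
There is an absolute constant $\Lambda\ge1$ with the following property. Let $\omega$ be a regular solution, $x\in\R^2$ and $s\ne t$. Set $\tau:=|t-s|$ and $R:=\rho_s(x,\Lambda\tau)$. Then
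\begin{gather}
|X_{s,t}(x)-x|\le R,\label{e:local1}\\
\big|X_{s,t}(x)-x-(t-s)(K_R*\omega_s)(x)\big|^2\lesssim\tau R\,G_s(x,R).\label{e:local2}
\end{gather}
\end{theorem}

By Lemma~\ref{l:rho}(1), estimate \eqref{e:local1} is the same as \eqref{e:intro-local}.

In the next two subsections we fix a regular solution, a compact time interval $T$ and a number $\Lambda\ge1$, and we \emph{assume} that
\begin{equation}\label{e:H}\tag{$\mathrm H_\Lambda$}
|X_{s,t}(x)-x|\le\rho_s(x,\Lambda|t-s|)\qquad\text{for all }x\in\R^2\text{ and all distinct }s,t\in T .
\end{equation}
It is essential that the constants implicit in $\lesssim$ do not depend on $\Lambda$.

We first record some consequences of \eqref{e:H}. Let $s,\sigma\in T$, $\tau>0$, $|\sigma-s|\le\tau$, $r=\rho_s(x,\Lambda\tau)$ and $d=|x-y|$. By Lemma~\ref{l:rho}(3),
\begin{equation}\label{e:move}
|X_{s,\sigma}(y)-y|\le\sqrt{r(r+d)}\le r+\frac d2,\qquad
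\frac d2-r\le|X_{s,\sigma}(y)-x|\le\frac{3d}2+r .
\end{equation}
In particular,
\begin{equation}\label{e:Pstable}
r+|X_{s,\sigma}(y)-x|\ge\frac{r+d}3,\qquad P_\sigma(x,r)\le3P_s(x,r)=\frac{3r}{\Lambda\tau}.
\end{equation}

\subsection{Mean square displacement}
Assumption \eqref{e:H} bounds the square of the displacement by $r^2=\Lambda\tau\cdot rP_s(x,r)$. This is not enough to control $Q_I$, because vorticity close to $x$ is counted at every scale. We show that on average only the vorticity at distance comparable to $r$ counts. Let $w(z):=\min\{z^2,1/z\}$ for $z\ge0$, and
\[
b_{s,\tau}(x):=\int w\Big(\frac{|x-y|}{\rho_s(x,\Lambda\tau)}\Big)\dd\omega_s(y).
\]
By Lemma~\ref{l:rho}(2), the radii $r_k=\rho_s(x,\Lambda2^{-k}\tau)$ satisfy $r_{k+1}\le r_k/\sqrt2$. Summing separately over $r_k\ge d$ and $r_k<d$, we get $\sum_{k\ge0}w(d/r_k)\lesssim r_0/(r_0+d)$ for all $d\ge0$. Hence
\begin{equation}\label{e:bsum}
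\sum_{k\ge0}b_{s,2^{-k}\tau}(x)\lesssim r_0P_s(x,r_0)=\frac{\rho_s(x,\Lambda\tau)^2}{\Lambda\tau}\le M .
\end{equation}

\begin{lemma}\label{l:meansquare}
Assume \eqref{e:H}. Let $s,t\in T$, $\tau>0$ and $|t-s|\le\tau$. Let $E,E'$ be Borel sets such that $B(y,\rho_s(y,\Lambda\tau))\subset E'$ for all $y\in E$. Then
\[
\int_E|X_{s,t}(y)-y|^2\dd\omega_s(y)\lesssim\Lambda\tau\int_{E'}b_{s,\tau}\dd\omega_s .
\]
\end{lemma}

\begin{proof}
Write $r(y)=\rho_s(y,\Lambda\tau)$, $b=b_{s,\tau}$ and $D(y)=|X_{s,t}(y)-y|$.

\STEP{1: a localized moment of inertia.} We claim that
\begin{equation}\label{e:inertia}
\int_{B(x,r(x))}D^2\dd\omega_s\lesssim r(x)^2\,b(x)\qquad\text{for every }x\in\R^2 .
\end{equation}
Take $x=0$ and $r=r(0)$. Fix once and for all a smooth function $f$, positive off the origin, with $f(y)=|y|^2$ for $|y|\le1$ and $f(y)=1/|y|$ for $|y|\ge2$. Set
\[
\varphi(y):=r^2f(y/r),\qquad F(\sigma):=\int\varphi\dd\omega_\sigma .
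\]
Then $F(s)\lesssim r^2b(0)$ and $F'(\sigma)=\langle\nnu(\omega_\sigma),\nabla\varphi\rangle$. By Lemma~\ref{l:kernel},
\[
\big|(\nabla\varphi(y)-\nabla\varphi(z))\cdot K(y-z)\big|\lesssim\frac{r^2}{(r+|y|)(r+|z|)} .
\]
The left-hand side vanishes if $y,z\in B(0,r)$, since $K(y-z)\perp y-z$. For $|y|\ge r$ we have $(r+|y|)^{-1}\lesssim r^{-3}\varphi(y)$. Hence, by \eqref{e:Pstable}, for $\sigma$ between $s$ and $t$,
\[
|F'(\sigma)|\lesssim\frac{P_\sigma(0,r)}r\,F(\sigma)\lesssim\frac{F(\sigma)}{\tau}.
\]
Gronwall's lemma gives $F(t)\lesssim F(s)$. If $|y|<r$, then $|X_{s,t}(y)|\le5r/2$ by \eqref{e:move}, so that $D(y)^2\lesssim\varphi(y)+\varphi(X_{s,t}(y))$. Integrating, we obtain \eqref{e:inertia}.

\STEP{2: averaging.} By the definitions of $r$ and $b$,
\[
\frac{r(y)^2}{\Lambda\tau}=r(y)P_s(y,r(y))\lesssim b(y)+\omega_s\big(B(y,r(y)/2)\big).
\]
We multiply by $D(y)^2/r(y)^2\le1$ and integrate over $E$:
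\begin{equation}\label{e:average}
\frac1{\Lambda\tau}\int_ED^2\dd\omega_s\lesssim\int_Eb\dd\omega_s+\int_E\int_{B(y,r(y)/2)}\frac{D(y)^2}{r(y)^2}\dd\omega_s(x)\dd\omega_s(y).
\end{equation}
In the double integral $x\in E'$, and $|r(x)-r(y)|\le r(y)/4$ by Lemma~\ref{l:rho}(3). Thus $y\in B(x,r(x))$ and $r(x)\le\frac54r(y)$. By Fubini's theorem and \eqref{e:inertia}, the double integral is $\lesssim\int_{E'}b\dd\omega_s$. Since $E\subset E'$, the lemma follows from \eqref{e:average}.
\end{proof}

\begin{lemma}\label{l:Q}
Assume \eqref{e:H}. Let $I=[s,t]\subset T$ and $\tau=t-s>0$. Let $E,E'$ be Borel sets such that $B(y,\rho_\sigma(y,\Lambda\tau))\subset E'$ for all $\sigma\in I$ and $y\in X_{s,\sigma}(E)$. Then
\[
\int_EQ_I\big(X_{s,\cdot}(y)\big)\dd\omega_s(y)\lesssim\frac1\tau\int_I\int_{E'}\rho_\sigma(x,\Lambda\tau)^2\dd\omega_\sigma(x)\dd\sigma .
\]
\end{lemma}

\begin{proof}
Let $[t_1,t_2]\in\cD_k(I)$ and $\sigma\in[t_1,t_2]$. With $y'=X_{s,\sigma}(y)$ we have
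\[
|X_{s,t_2}(y)-X_{s,t_1}(y)|\le|X_{\sigma,t_2}(y')-y'|+|X_{\sigma,t_1}(y')-y'| .
\]
Lemma~\ref{l:meansquare}, applied at time $\sigma$ to the set $X_{s,\sigma}(E)$ and with $2^{-k}\tau$ in place of $\tau$, yields
\[
\int_E|X_{s,t_2}(y)-X_{s,t_1}(y)|^2\dd\omega_s(y)\lesssim\Lambda2^{-k}\tau\int_{E'}b_{\sigma,2^{-k}\tau}\dd\omega_\sigma .
\]
We average over $\sigma\in[t_1,t_2]$, sum over $\cD_k(I)$ and over $k\ge0$, and use \eqref{e:bsum}.
\end{proof}

\subsection{Localized winding numbers}

\begin{proposition}\label{p:taylor}
There is an absolute constant $\Lambda_0\ge1$ such that, if $\Lambda\ge\Lambda_0$ and \eqref{e:H} holds, then \eqref{e:local2} holds for all $x\in\R^2$ and all distinct $s,t\in T$, with a constant independent of $\Lambda$.
\end{proposition}

\begin{proof}
Equation \eqref{e:Euler}, assumption \eqref{e:H} and estimate \eqref{e:local2} are invariant under the change of variables $(t,x_1,x_2)\mapsto(-t,x_1,-x_2)$. So we may assume $s<t$. Let $I=[s,t]$, let $\tau$ and $R$ be as in Theorem~\ref{t:local}, and set
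\[
G:=G_s(x,R),\qquad m:=\omega_s\big(\overline B(x,102R)\big),\qquad E:=\overline B(x,20R),\qquad E':=\overline B(x,50R).
\]
By the definitions of $G$ and $R$,
\begin{equation}\label{e:mG}
m\lesssim RG,\qquad G\le P_s(x,R)=\frac R{\Lambda\tau}.
\end{equation}
Fix a unit vector $e$. Let $r_0$, $c$, $Z_y$ and $W$ be as in Lemma~\ref{l:extremal}.

\STEP{1: localization.} By \eqref{e:extremal} and \eqref{e:move}, we have $r_0-R\le|c(t)-c(s)|\le R+r_0/2$. So $r_0\le4R$, and $|c(\sigma)-x|\le7R$ on $I$. Using \eqref{e:move} and \eqref{e:Pstable} again, we find for $\sigma\in I$
\begin{gather}
|Z_y(\sigma)|\le2R\ \Longrightarrow\ y\in E,\qquad\qquad\omega_\sigma(E')\le m,\label{e:loc1}\\
R+|x-y|\lesssim R+|Z_y(\sigma)|,\qquad\qquad P_\sigma(c(\sigma),R)\lesssim R/\tau .\label{e:loc2}
\end{gather}
Moreover $X_{s,\sigma}(E)\subset\overline B(x,31R)$. By \eqref{e:Pstable} we have $\rho_\sigma(x,\Lambda\tau)\le3R$, whence $\rho_\sigma(y,\Lambda\tau)\le3R+|x-y|/2$ for all $y$. Thus Lemma~\ref{l:Q} applies to $E$ and $E'$, and gives
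\begin{equation}\label{e:Qloc}
\int_EQ_I\big(X_{s,\cdot}(y)\big)\dd\omega_s(y)\lesssim R^2m .
\end{equation}

\STEP{2: lower bound for the winding of the nearby vorticity.} Split $c'=U+V$, where
\[
U(\sigma):=(K_R*\omega_\sigma)(c(\sigma)),
\]
and set
\[
n(\sigma):=\int\chi_R(Z_y(\sigma))\,K(Z_y(\sigma))\cdot Z_y'(\sigma)\dd\omega_s(y).
\]
We claim that
\begin{equation}\label{e:lower}
\frac12|V(\sigma)|^2-n(\sigma)\lesssim\frac m\tau\qquad\text{for all }\sigma\in I .
\end{equation}
Fix $\sigma$ and move the origin to $c(\sigma)$. For $\mu:=\chi_R\,\omega_\sigma$ we have $V=(K*\mu)(0)$ and $n=\int K(y)\cdot(u(y)-u(0))\dd\mu(y)$. Write $u=K*\mu+K*(\omega_\sigma-\mu)$. Lemma~\ref{l:melnikov} gives $n\ge\frac12|V|^2+\mathcal E$, where
\[
\mathcal E:=\iint g(y,z)\cdot\big(K(y-z)-K(-z)\big)\dd\omega_\sigma(y)\dd\omega_\sigma(z),\qquad g(y,z):=\chi_R(y)\big(1-\chi_R(z)\big)K(y).
\]
Note that $g(y,z)=0$ unless $|y|\le2R$ and $|z|\ge R$. Let $A:=\{R/2<|y|<4R\}$.

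If $(y,z)\notin A\times A$ and $g(y,z)\ne0$, then $|y|\le|z|/2$. Since $|K(p)-K(q)|=|p-q|/(2\pi|p||q|)$, the integrand is $\lesssim|z|^{-2}$ in absolute value.

On $A\times A$ we have $|g(y,z)\cdot K(-z)|\lesssim R^{-2}$. As $K$ is odd, the remaining term $g(y,z)\cdot K(y-z)$ has the same integral over $A\times A$ as $\frac12(g(y,z)-g(z,y))\cdot K(y-z)$. This is also $\lesssim R^{-2}$ in absolute value, because $|g(y,z)-g(z,y)|\lesssim|y-z|/R^2$ there.

Altogether, $|\mathcal E|\lesssim\omega_\sigma(B(c(\sigma),4R))\,P_\sigma(c(\sigma),R)/R$. Since $B(c(\sigma),4R)\subset E'$, claim \eqref{e:lower} follows from \eqref{e:loc1} and \eqref{e:loc2}.

\STEP{3: upper bound.} By Fubini's theorem and \eqref{e:loc1}, $\int_In\dd\sigma=\int_EN\dd\omega_s$, where
\[
N(y):=\int_I\chi_R(Z_y)\,K(Z_y)\cdot Z_y'\dd\sigma=\frac{W(y)}{2\pi}-\int_IK_R(Z_y)\cdot Z_y'\dd\sigma .
\]
We have $|K_R|\lesssim R^{-1}$ and $\Lip(K_R)\lesssim R^{-2}$. So \eqref{e:extremal} and \eqref{e:young} with $k=0$ give
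\[
|N(y)|\lesssim1+\frac{|Z_y(t)-Z_y(s)|}R+\frac{Q_I(Z_y)}{R^2}\lesssim1+\frac{Q_I(X_{s,\cdot}(y))+Q_I(c)}{R^2}.
\]
By \eqref{e:loc2}, $|U|\lesssim R/\tau$. Hence $Q_I(c)\lesssim R^2+\tau\int_I|V|^2$ by \eqref{e:QH1}. Combining this with \eqref{e:lower}, \eqref{e:Qloc} and \eqref{e:mG}, we obtain
\[
\int_I|V|^2\lesssim m+\frac{m\tau}{R^2}\int_I|V|^2\lesssim m+\frac1\Lambda\int_I|V|^2 .
\]
If $\Lambda_0$ is a sufficiently large absolute constant, the last term can be absorbed. Therefore
\begin{equation}\label{e:V}
\int_I|V|^2\lesssim m\lesssim RG .
\end{equation}

\STEP{4: conclusion.} By \eqref{e:move} and Step 1, $|Z_y(\sigma)-(y-x)|\le8\sqrt{R(R+|x-y|)}$. Lemma~\ref{l:kernel} and \eqref{e:loc2} then yield
\[
\big|U(\sigma)-(K_R*\omega_s)(x)\big|\le\int\big|K_R(Z_y(\sigma))-K_R(y-x)\big|\dd\omega_s(y)\lesssim G .
\]
By \eqref{e:extremal} we have $(X_{s,t}(x)-x)\cdot e\le\int_I(U+V)\cdot e\dd\sigma$. Using \eqref{e:V} and $\tau G\le R$, we conclude that
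\[
\big(X_{s,t}(x)-x-\tau(K_R*\omega_s)(x)\big)\cdot e\lesssim\tau G+\sqrt{\tau RG}\lesssim\sqrt{\tau RG}.
\]
As $e$ is arbitrary, this is \eqref{e:local2}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:local}}
Fix a regular solution and a compact interval $T$. Let $s,t\in T$ be distinct, and write $D=|X_{s,t}(x)-x|$.

\smallskip\noindent\textbf{Claim 1:} \emph{\eqref{e:H} holds for all sufficiently large $\Lambda$, depending on $\omega$ and $T$.} Since $(1+|x|)|u|$ is bounded on $T\times\R^2$, the displacements are uniformly bounded, and then $D\le A\tau/(1+|x|)$ for some $A=A(\omega,T)$. As the supports of the $\omega_s$ are uniformly bounded, we also have $P_s(x,D)\ge A^{-1}/(1+|x|)$, after enlarging $A$. Thus $D\le A^2\tau P_s(x,D)$, and we apply Lemma~\ref{l:rho}(1).

\smallskip\noindent\textbf{Claim 2:} \emph{there is an absolute constant $\Lambda_1\ge\Lambda_0$ such that \eqref{e:H} implies $(\mathrm H_{\Lambda/2})$ whenever $\Lambda\ge\Lambda_1$.} By Proposition~\ref{p:taylor} and \eqref{e:mG},
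\[
D\lesssim\tau P_s(x,R)+\sqrt{\tau R\,G_s(x,R)}\le\frac R\Lambda+\frac R{\sqrt\Lambda}.
\]
If $\Lambda_1$ is large enough, this gives $D\le R/2$. By Lemma~\ref{l:rho}(2), $R/2\le\rho_s(x,\Lambda\tau/2)$, which proves the claim.

\smallskip
By Claim 1, $(\mathrm H_{2^j\Lambda_1})$ holds for some $j$. Applying Claim 2 repeatedly, we reach $(\mathrm H_{\Lambda_1})$. Since $T$ is arbitrary, \eqref{e:local1} holds with $\Lambda=\Lambda_1$, and \eqref{e:local2} follows from Proposition~\ref{p:taylor}. \qed

\section{The superposition principle}\label{s:super}

From now on $\Lambda$ is the absolute constant of Theorem~\ref{t:local}, so that Lemmas~\ref{l:meansquare} and~\ref{l:Q} hold for every regular solution. The following theorem applies in particular to every limit solution.

\begin{theorem}\label{t:super}
Let $\omega^n$ be regular solutions with flows $X^n$, and suppose that $\omega_0^n$ converges narrowly to a measure of mass $M>0$. Let $\eeta^n$ be the image of $\omega^n_0$ under $x\mapsto X^n_{0,\cdot}(x)\in\Gamma$. Then a subsequence of $(\eeta^n)_n$ converges narrowly to a measure $\eeta$ on $\Gamma$, and the following facts hold.
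\begin{enumerate}
\item \emph{(Marginals.)} Along this subsequence, $\omega^n_t\to\omega_t:=(\sfe_t)_\sharp\eeta$ narrowly for every $t\in\R$.
\item \emph{(Characteristics.)} Every $\gamma\in\spt\eeta$ satisfies, for all $s\ne t$,
\begin{equation}\label{e:curves}
|\gamma(t)-\gamma(s)|^2\le3M|t-s|,\qquad|\gamma(t)-\gamma(s)|\le\rho_s\big(\gamma(s),\Lambda|t-s|\big).
\end{equation}
At every time $s$ such that $P_s(\gamma(s),0)<\infty$, the curve $\gamma$ is differentiable and
\begin{equation}\label{e:ODE}
\gamma'(s)=(K*\omega_s)(\gamma(s)).
\end{equation}
\item \emph{(Half a derivative.)} For every $s\in\R$ and every compact interval $I$,
\begin{equation}\label{e:half}
\int_\Gamma\int_\R\frac{|\gamma(t)-\gamma(s)|^2}{|t-s|^2}\dd t\dd\eeta(\gamma)\lesssim M^2,\qquad\int_\Gamma Q_I\dd\eeta\lesssim M^2|I| .
\end{equation}
In particular, $\eeta$-a.e.\ curve belongs to $H^{1/2}_{\rm loc}(\R;\R^2)$ and has line integrals on $I$.
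\item \emph{(Flux.)} If $\omega_t$ has no atoms for a.e.\ $t\in I$, then for every bounded Lipschitz field $\xi\colon I\times\R^2\to\R^2$
\begin{equation}\label{e:fluxrep}
\int_I\langle\nnu(\omega_t),\xi(t,\cdot)\rangle\dd t=\int_\Gamma\Big(\int_I\xi\cdot\mathrm d\gamma\Big)\dd\eeta(\gamma).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M_n\to M$ be the circulations, and let $\overline M:=\sup_nM_n$.

\STEP{1: compactness.} By Theorem~\ref{t:holder}, each $\eeta^n$ is carried by the closed set
\[
\mathcal K:=\big\{\gamma\in\Gamma:|\gamma(t)-\gamma(s)|^2\le3\overline M|t-s|\text{ for all }s,t\big\}.
\]
The measures $(\sfe_0)_\sharp\eeta^n=\omega^n_0$ are tight. By the theorems of Arzel\`a--Ascoli and Prokhorov, a subsequence (not relabelled) converges narrowly to a measure $\eeta$ carried by $\mathcal K$. Since $\omega^n_t=(\sfe_t)_\sharp\eeta^n$, we obtain (1).

\STEP{2: proof of (2).} Every $\gamma\in\spt\eeta$ is the limit of curves $\gamma_n\in\spt\eeta^n$, see \cite[Prop.~5.1.8]{AGS08}, and each $\gamma_n$ is a trajectory of $X^n$. Fix $s\ne t$, and put $x=\gamma(s)$ and $\tau=|t-s|$. By Lemma~\ref{l:rho}(4),
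\[
R_n:=\rho_{\omega^n_s}(\gamma_n(s),\Lambda\tau)\longrightarrow R:=\rho_s(x,\Lambda\tau)>0 .
\]
Hence \eqref{e:curves} follows from \eqref{e:holder} and \eqref{e:local1}. The integrands defining $(K_{R_n}*\omega^n_s)(\gamma_n(s))$ and $G_{\omega^n_s}(\gamma_n(s),R_n)$ converge uniformly to bounded continuous functions. So \eqref{e:local2} passes to the limit as well:
\begin{equation}\label{e:taylorlimit}
\big|\gamma(t)-\gamma(s)-(t-s)(K_R*\omega_s)(x)\big|^2\lesssim\tau R\,G_s(x,R).
\end{equation}
Suppose that $P_s(x,0)<\infty$, and let $t\to s$. Then $R\le\Lambda\tau P_s(x,0)\to0$. By dominated convergence, $G_s(x,R)\to0$ and $(K_R*\omega_s)(x)\to(K*\omega_s)(x)$. The right-hand side of \eqref{e:taylorlimit} is therefore $o(\tau^2)$, which proves \eqref{e:ODE}.

\STEP{3: proof of (3).} Apply Lemma~\ref{l:meansquare} to $\omega^n$, with $E=E'=\R^2$ and $\tau=2^k$, on each range $2^{k-1}<|t-s|\le2^k$, $k\in\Z$. The bound $M_n$ in \eqref{e:bsum} is uniform in $\tau$, so
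\[
\int_\Gamma\int_\R\frac{|\gamma(t)-\gamma(s)|^2}{|t-s|^2}\dd t\dd\eeta^n(\gamma)\lesssim\int\sum_{k\in\Z}b^n_{s,2^k}\dd\omega^n_s\lesssim M_n^2 ,
\]
where $b^n$ is the function $b$ associated with $\omega^n$. The inner integral on the left is lower semicontinuous in $\gamma$ by Fatou's lemma. This gives the first bound in \eqref{e:half}.

Next, set $\ell_k:=(\Lambda\overline M2^{-k}|I|)^{1/2}$ and
\[
\varepsilon_k:=\int_I\iint\frac{\ell_k}{\ell_k+|y-z|}\dd\omega_\sigma(y)\dd\omega_\sigma(z)\dd\sigma\le M^2|I| .
\]
Define $\varepsilon^n_k$ in the same way from $\omega^n$. By (1), $\varepsilon^n_k\to\varepsilon_k$ as $n\to\infty$. For $\tau=2^{-k}|I|$, the radius $r=\rho_{\omega^n_\sigma}(y,\Lambda\tau)$ is at most $\ell_k$, so that
\[
r^2/\tau=\Lambda rP_{\omega^n_\sigma}(y,r)\le\Lambda\ell_kP_{\omega^n_\sigma}(y,\ell_k).
\]
Since $Q^k_I=\sum_{J\in\cD_k(I)}Q_J$, Lemma~\ref{l:Q} with $E=E'=\R^2$ and lower semicontinuity give
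\begin{equation}\label{e:tails}
\int_\Gamma Q^k_I\dd\eeta^n\lesssim\varepsilon^n_k,\qquad\int_\Gamma Q^k_I\dd\eeta\lesssim\varepsilon_k .
\end{equation}
For $k=0$ this is the second bound in \eqref{e:half}.

\STEP{4: proof of (4).} Identity \eqref{e:fluxrep} holds for $\omega^n$ and $\eeta^n$, because both sides equal $\int_I\int\xi\cdot u^n\dd\omega^n_t\dd t$. We pass to the limit on each side.

On the left we use the argument of \cite{Del91,Sch95}. The integrand in \eqref{e:flux} is bounded and continuous off the diagonal, and the diagonal is $\omega_t\otimes\omega_t$-negligible for a.e.\ $t\in I$. Hence the left-hand sides converge.

On the right, the Riemann sum $S_k$ is bounded and continuous on $\mathcal K$, so $\int S_k\dd\eeta^n\to\int S_k\dd\eeta$ for each $k$. By \eqref{e:young} and \eqref{e:tails},
\[
\limsup_{n\to\infty}\Big|\int_\Gamma\Big(\int_I\xi\cdot\mathrm d\gamma\Big)\dd\eeta^n-\int_\Gamma\Big(\int_I\xi\cdot\mathrm d\gamma\Big)\dd\eeta\Big|\lesssim\Lip(\xi)\big(\varepsilon_k+2^{-k}\overline M|I|^2\big).
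\]
Since the diagonal is negligible, $\varepsilon_k\to0$ as $k\to\infty$ by dominated convergence. This proves \eqref{e:fluxrep}.
\end{proof}

\subsection{Vortex sheets and point vortices}
We recall Delort's theorem \cite{Del91}; see also \cite{Maj93} and \cite[Ch.~11]{MB02}. Let $\omega_0\in\Mp\cap H^{-1}(\R^2)$ have compact support, and let $\omega^n$ be the regular solutions whose data are standard mollifications of $\omega_0$. Then $\omega^n_t(B(x,r))\to0$ as $r\to0$, uniformly in $n$ and $x$ and locally uniformly in $t$. Moreover, for every subsequential limit $\omega$, the field $K*\omega\in L^\infty_{\rm loc}(\R;L^2_{\rm loc})$ is a weak solution of the Euler equations. In particular the limits have no atoms, and Theorem~\ref{t:super} yields the following.

\begin{corollary}[Lagrangian structure of Delort's solutions]\label{c:delort}
For every compactly supported $\omega_0\in\Mp\cap H^{-1}(\R^2)$, each weak solution given by this construction has the form $\omega_t=(\sfe_t)_\sharp\eeta$, where $\eeta$ satisfies \eqref{e:curves}--\eqref{e:fluxrep} as in Theorem~\ref{t:super}, for all times. In particular, the $\infty$-Wasserstein distance between $\omega_s/M$ and $\omega_t/M$, and the Hausdorff distance between their supports, are at most $\sqrt{3M|t-s|}$.
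\end{corollary}

\begin{remark}[The Birkhoff--Rott equation]
As $\Gamma$ is Polish, $\eeta$ is the image of the Lebesgue measure on $[0,M]$ under a Borel map $a\mapsto z(\cdot,a)$. In terms of $z$, identity \eqref{e:fluxrep} is the equation
\[
\partial_tz(t,a)=\mathrm{p.v.}\int_0^MK\big(z(t,a)-z(t,a')\big)\dd a',
\]
tested against $\xi(t,z(t,a))$ and symmetrized in $a$ and $a'$. In this sense the Birkhoff--Rott equation has a global solution for all these data. Example~\ref{ex:circle} shows that the individual curves need not move with the principal value velocity.
\end{remark}

\begin{corollary}[Point vortices]\label{c:points}
Let $z_1,\dots,z_N$ solve $z_i'=\sum_{j\ne i}a_jK(z_i-z_j)$, with all $a_j>0$ and distinct initial positions. Then
\[
|z_i(t)-z_i(s)|^2\le3\,(a_1+\dots+a_N)\,|t-s|\qquad\text{for all }i\text{ and all }s,t\in\R .
\]
Moreover, if a sequence of such systems is given and the measures $\sum_ia_i\delta_{z_i(t)}$ converge narrowly to $\omega_t\in\Mp$ for every $t$, then $(\omega_t)_t$ is a limit solution.
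\end{corollary}

\begin{proof}
Positive vortices never collide. By the theorem of Marchioro and Pulvirenti \cite{MP93}, the Euler solutions starting from $\sum_ia_i\varepsilon^{-2}\psi((\cdot-z_i(0))/\varepsilon)$, with $\psi$ a standard mollifier, converge narrowly to $\sum_ia_i\delta_{z_i(t)}$ at every time as $\varepsilon\to0$. Let $\eeta$ be given by Theorem~\ref{t:super}. Every $\gamma\in\spt\eeta$ satisfies $\gamma(t)\in\{z_1(t),\dots,z_N(t)\}$ for all $t$, so by continuity it is one of the $z_i$. Each $z_i$ occurs, because $a_i>0$. The estimate now follows from \eqref{e:curves}.

For the last statement, a diagonal argument gives regular solutions that converge to $\omega_t$ at all rational times. By \eqref{e:holder} and the estimate just proved, all the curves of measures involved are equicontinuous in the bounded Lipschitz distance. The convergence therefore holds at all times.
\end{proof}

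Thus Theorem~\ref{t:super} also covers the weak solutions obtained from positive point vortices in \cite{Sch96}.

\section{Examples}\label{s:examples}

The first example shows that Corollary~\ref{c:delort} goes beyond the theory of measure fluxes, and that its H\"older exponent is optimal even for locally finite energy.

\begin{example}\label{ex:log}
Let $\omega$ be the radial measure supported in $\overline B(0,1/e)$ with
\[
\omega(B(0,r))=m(r):=\frac1{\log(1/r)}\qquad\text{for }0<r\le1/e .
\]
In this disc $|u(x)|=m(|x|)/(2\pi|x|)$. Hence $u\in L^2_{\rm loc}$ and $\omega\in H^{-1}$. The radial mollifications of $\omega$ are stationary, so $\omega_t\equiv\omega$ is one of the solutions of Corollary~\ref{c:delort}. Away from the origin $\nnu(\omega)=u\,\omega$, and
\[
\int|u|\dd\omega=\int_0^{1/e}\frac{m(r)m'(r)}{2\pi r}\dd r=\infty .
\]
So $\nnu(\omega)$ is not a measure.

We have $P_\omega(x,0)<\infty$ for $x\ne0$. By \eqref{e:ODE}, $\eeta$-a.e.\ curve is a rotation at some radius $r$, with angular velocity $m(r)/(2\pi r^2)$. The mean length of the curves on $[0,1]$ is therefore infinite. For small $r$, half a turn shows that the $\mathrm C^\alpha([0,1])$ seminorm of such a curve is $\gtrsim r^{1-2\alpha}m(r)^\alpha$. For $\frac12<\alpha\le1$ this is unbounded, and not even integrable with respect to $m'(r)\dd r$.
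\end{example}

The second example concerns the role of the assumptions.

\begin{example}
Two vortices of circulation $M/2$ at distance $d$ rotate about their midpoint and exchange positions in time $\tau=2\pi^2d^2/M$. Each has then moved by $d=(M\tau/2\pi^2)^{1/2}$. Since $d$ is arbitrary, \eqref{e:holder} is optimal at every time scale, up to the value of the constant. Each vortex has speed $M/(4\pi d)$, so the $W_1$-variation of $t\mapsto\omega_t$ admits no bound in terms of $M$.

Two vortices of circulations $\pm M/2$ at distance $d$ instead translate with speed $M/(4\pi d)$. The theorem of \cite{MP93} also applies to this pair. Letting $d\to0$, we see that for vorticity of both signs no modulus of continuity of the trajectories can depend on $\|\omega\|_{L^1}$ alone.
\end{example}

\end{document}
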